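\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theorem-section}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example-section}[theorem-section]{Example}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Db}{\op{D}^{\op{b}}}
\newcommand{\Dqc}{\op{D}_{\op{qc}}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
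\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}

\title[HPD via non-elementary wall-crossings]{Homological Projective Duality via Non-Elementary Wall-Crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ballard, Deliu, Favero, Isik and Katzarkov obtained Lefschetz decompositions and Landau--Ginzburg homological projective duals from elementary wall-crossings. We obtain both for projective quotients of vector bundles by reductive groups of any rank, with any number of unstable strata, whenever the fiber is quasi-symmetric for the kernel of the polarizing character. Strictly semistable points are allowed, and no genericity is assumed. For arbitrary representations the statement in this form is false, and we prove it up to a correction term.
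\end{abstract}
\maketitle

\section{Introduction}

Kuznetsov's Homological Projective Duality (HPD) \cite{Kuz} describes the derived categories of all linear sections of a variety at once. Its input is a Lefschetz decomposition, and its output is a category over the dual projective space. The formal theory is now available in great generality \cite{Per,Ren1}. What remains difficult is to find Lefschetz decompositions and to describe their duals.

Ballard, Deliu, Favero, Isik and Katzarkov solved both problems for a GIT quotient lying on one side of an \emph{elementary} wall-crossing, that is, one with a single unstable stratum on each side. The dual is a Landau--Ginzburg (LG) model, and when the other side is empty they also describe all linear sections \cite[Theorems 3.1.2 and 3.1.3]{BDFIK}. Their applications, projective bundles and Veronese embeddings, are quotients of a vector bundle by $\gm$. They point out that Grassmannians and the examples of Hosono and Takagi require more complicated wall-crossings.

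In this paper we replace $\gm$ by an arbitrary reductive group $G$. Let $V$ be a representation on which a central one-parameter subgroup has positive weights, and let $\chi$ be a character of positive degree. Put $X=[V^{\op{ss}}(\chi)/G]$ and $H=(\ker\chi)^\circ$. Suppose that the $H$-weights $\beta_i$ of $V$ are quasi-symmetric. This holds if $V$ is self-dual as a representation of $H$, and so it holds for \emph{every} $V$ if the Weyl group of $H$ contains $-1$. Consider the irreducible representations $U$ of $G$ whose $\rho$-shifted highest weight for $H$ lies in the zonotope $\frac12\sum[0,\beta_i]$. We prove that those with
\[
0\le \deg U<h(U)
\]
give a full strong Lefschetz exceptional collection, where $h(U)$ is read off from the face containing that weight (Theorem \ref{thm:qs}). The collection is full in $\Db(X)$ if $X$ is an orbifold, and in the noncommutative resolution of \v Spenko and Van den Bergh \cite{SVdB} in general. The homological projective dual is the LG model of \cite{BDFIK}, subject to an explicit grade restriction, and the Fundamental Theorem of HPD holds for all linear sections (Theorem \ref{thm:hpd}). Everything is proved over a smooth base, and the bound on the degree of $\chi$ in \cite{BDFIK} is not needed. Theorem \ref{thm:hpd} is a general criterion, and it also applies to the Pl\"ucker embedding of every Grassmannian.

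One would like to drop quasi-symmetry. Examples of Efimov \cite{Ef} show that a Lefschetz collection of this kind then need not exist. We prove that for every $V$ the two sides are still related by semi-orthogonal decompositions, with one extra term which is a component of a category with a full exceptional collection (Theorem \ref{thm:all}). We do not treat wall-crossings with two nonempty sides.

The closest earlier results are the following. Grade-restricted LG duals were constructed for particular groups acting on copies of the standard representation: $\op{GL}_2$ in \cite{ADS}, $\op{O}_2$ in \cite{Ren2} and symplectic groups in \cite{RS}. Those papers go on to identify the dual geometrically, which we do not attempt. Chen, Guo and Romo \cite{CGR} proposed on physical grounds that LG duals exist for general gauged linear sigma models, including all Grassmannians. The zonotope comes from \cite{SVdB}; see also \cite{HLS,BPT}. When the action is generic and the boundary of the zonotope contains no shifted weights, \cite{SVdB} gives a noncommutative crepant resolution of the cone over $X$, and the exceptional collection can be extracted from it by Orlov's method \cite{Or}. For semisimple $H$ the boundary often cannot be avoided, and then the decomposition need not be rectangular. Halpern-Leistner and Kemboi \cite{HLK}, extending \cite{BH}, construct strong exceptional collections in any rank and prove them full when $G$ has rank two and the stabilizers are finite. Our vanishing theorem is a variant of theirs and of Van den Bergh's \cite{VdB}. The main new step is Proposition \ref{prop:bound}, a bound on the resolutions of simple modules, which gives fullness in every rank. The passage to linear sections follows ideas of \cite{Or,BDFIK,Ren1}.

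\section{Background}

We work over $\C$. All functors are derived, $\Hom$ denotes morphisms of all degrees, and $\Db$ is the bounded derived category of coherent sheaves. Components of semi-orthogonal decompositions are not required to be admissible.

\subsection{Quotients of vector bundles}

Let $G$ be a reductive group, not necessarily connected, with a central one-parameter subgroup $\lambda$. The \emph{degree} of an irreducible representation is its $\lambda$-weight. Fix a representation $V$ whose $\lambda$-weights are positive and a character $\chi$ of positive degree, and set
\[
\mu=\deg\det V,\qquad d=\deg\chi,\qquad H=(\ker\chi)^\circ.
\]
Then $G^\circ=H\cdot\lambda(\gm)$. We write $(n)$ for the twist of a sheaf or a representation by $\chi^n$.

Let $S$ be a smooth connected quasi-projective variety. Let $q:Q\to S$ be a vector bundle on which $G$ acts fiberwise, with fiber $V$. Zariski locally it is $S\times V$. Put $\cR_n=(q_*\cO_Q(n))^G$ and $\cR=\bigoplus_n\cR_n$. The zero locus $\cN\subset Q$ of $\cR_{>0}$ is the unstable locus for $\chi$, and fiberwise it is the null cone of $H$. We study
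\[
X=[(Q\setminus\cN)/G].
\]
This stack has the good moduli space $\op{Proj}_S\cR$. We write $j$ for the inclusion of the semistable locus. The semistable locus for $\chi^{-1}$ is empty.

For an irreducible representation $U$ and an equivariant complex $A$ on $Q$, put
\[
\cO(U)=\cO_Q\otimes U,\qquad \Gamma_U(A)=(q_*A\otimes U^*)^G,\qquad A_U=(A|_S\otimes U^*)^G,
\]
where $S\subset Q$ is the zero section. We say that $U$ \emph{occurs} in $A$ if $A_U\ne0$. We have $\Gamma_U(\cO(U))=\cO_S$, and $\Gamma_U(\cO(U'))=0$ if $U'\ne U$ and $\deg U'\le\deg U$. By the graded Nakayama lemma, each $A\in\Db([Q/G])$ is an iterated extension of the objects $\cO(U)\otimes A_U$, with those of highest degree mapping into $A$.

\subsection{Linear sections and LG models}

Let $\cL$ be a locally free sheaf of rank $r\ge0$ on $S$ with a map $\cL\to\cR_1$. Let $\iota:Q_\cL\to Q$ be the derived zero locus of $\cL(-1)\to\cO_Q$, whose structure sheaf is the Koszul algebra. Let $X_\cL\subset[Q_\cL/G]$ be the semistable locus. It is the ordinary linear section of $X$ when the latter has the expected dimension.

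We write $\cO_\cL(U)=\iota^*\cO(U)$. For $A$ on $[Q_\cL/G]$, the symbols $\Gamma_U(A)$ and $A_U$ refer to $\iota_*A$. Thus the representations occurring in $\cO_\cL(U)$ are $U,U(-1),\dots,U(-r)$. For a set $\Theta$ of irreducible representations, let
\[
\cD_\cL(\Theta)\subset\Db([Q_\cL/G])
\]
consist of the objects in which only members of $\Theta$ occur. We omit $\cL$ when it is zero.

\begin{lemma}\label{lem:bar}
Let $A,B\in\Dqc([Q_\cL/G])$. If $\Hom(\iota_*A(-n)\otimes F,\iota_*B)=0$ for all $n\ge1$ and $F\in\Db(S)$, then $\Hom(A,B)=\Hom(\iota_*A,\iota_*B)$.
\end{lemma}

\begin{proof}
The normalized bar resolution presents $\Hom(A,B)$ as the totalization of the complexes $\Hom((\cO_{Q_\cL}/\cO_Q)^{\otimes p}\otimes\iota_*A,\iota_*B)$, $p\ge0$. The quotient $\cO_{Q_\cL}/\cO_Q$ is built from the sheaves $\wedge^i\cL(-i)$ with $i\ge1$, so only $p=0$ contributes.
\end{proof}

Let $\widetilde Q=Q\times_S\op{Tot}(\cL)$, where $G$ acts on the second factor by $\chi^{-1}$ and an extra $\gm$ dilates it. Evaluation of sections is a $G$-invariant function $w$ on $\widetilde Q$. We write $\op{D}(-,w)$ for the derived category of coherent factorizations, as in \cite[\S2.1]{BDFIK}.

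\begin{theorem}\label{thm:koszul}
There is an equivalence $\Db([Q_\cL/G])\cong\op{D}([\widetilde Q/G\times\gm],w)$, linear over $[Q/G]$, which identifies $\iota_*$ with restriction to $Q\subset\widetilde Q$. It sends $\cO_\cL(U)$ to a factorization supported on $Q$.
\end{theorem}

\begin{proof}
This is Koszul duality; see \cite[Theorem 3.6 and Remark 4.7]{Isik}, \cite{Sh}, and \cite{Hi,To} for group actions. The functor is $A\mapsto(A\otimes\Sym(\cL^*(1)),\,d_A+\sum\theta_ip_i)$, where $\theta_i$ and $p_i$ are dual local bases of $\cL$ and $\cL^*$. The compatibilities are visible from this formula.
\end{proof}

We use the convention $\PP_S(\cE)=\op{Proj}\Sym\cE$. Removing $Q$ from $\widetilde Q$ leaves the LG model $([Q\times_S\PP_S(\cL^*)/G],w)$ of \cite[Theorem 3.1.3]{BDFIK}, in which $w$ is a section of $\cO(\chi)\boxtimes\cO_{\PP_S(\cL^*)}(1)$. We obtain a restriction functor
\[
j_-^*:\Db([Q_\cL/G])\to\op{D}([Q\times_S\PP_S(\cL^*)/G],w).
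\]

\begin{theorem}\label{thm:bfk}
The functor $j_-^*$ restricts to an equivalence on $\cD_\cL(\{U:0\le\deg U<rd\})$.
\end{theorem}

\begin{proof}
This is the window theorem \cite{Seg,BFK,HL} for the single stratum $Q\subset\widetilde Q$. It is the attracting locus of $\lambda$, and its conormal bundle has total weight $rd$.
\end{proof}

\subsection{Windows}

\begin{definition}
A \emph{window} is a set $\Omega$ of irreducible representations of $G$ which is a finite union of orbits of the twist $(1)$. It determines three categories.
\begin{itemize}
\item $\cT\subset\Db(X)$ is the thick subcategory generated by $\cO(U)\otimes\Db(S)$ for $U\in\Omega$.
\item $\cT_\cL\subset\Db(X_\cL)$ consists of the objects whose direct image on $X$ lies in $\cT$.
\item $\cY_\cL\subset\op{D}([Q\times_S\PP_S(\cL^*)/G],w)$ consists of the factorizations whose restriction to the zero section $\PP_S(\cL^*)$ has only members of $\Omega$ in its cohomology sheaves.
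\end{itemize}
\end{definition}

The last condition makes sense because $w$ vanishes on the zero section and $G$ acts trivially there.

Let $\Theta$ be a set of irreducible representations which is stable under $(-1)$. Let $\pi_\Theta$ be the right adjoint projector of $\Dqc([Q_\cL/G])$ onto the localizing subcategory generated by $\cO_\cL(U)\otimes\Db(S)$, $U\in\Theta$. Its kernel is defined by $\Gamma_U=0$ for $U\in\Theta$. The functor $\iota_*$ and restriction to open subsets of $S$ preserve both the image and the kernel, so they commute with $\pi_\Theta$. For $U$ in a window $\Omega$, put
\[
\Delta_U=\pi_\Omega(\cO_S\otimes U).
\]
Then $\Gamma_U(\Delta_U)=\cO_S$, and $\Gamma_{U'}(\Delta_U)=0$ for the other $U'\in\Omega$.

Suppose for a moment that $S$ is a point and $\cL=0$. Let $U_0$ be the sum of the members of $\Omega$ with degree in $[0,d)$. The functors $\Gamma_U$ identify the image of $\pi_\Omega$ with the derived category of graded modules over
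\[
\Lambda=\bigoplus_{n\ge0}\Hom(\cO(U_0),\cO(U_0)(n)),
\]
which is a finite $\cR$-algebra. The $\cO(U)$ are the indecomposable projective modules and the $\Delta_U$ are the simple modules. A representation $U'$ occurs in $\Delta_U$ exactly when $\cO(U')$ appears in its minimal resolution. We call $\Omega$ \emph{regular} if these resolutions are finite. Equivalently, $\Lambda$ has finite global dimension. We now return to general $S$ and $\cL$, and write $\Omega_{<b}$ and $\Omega_{[a,b)}$ for the subsets defined by degree.

\begin{lemma}\label{lem:lift}
Let $\Omega$ be a regular window.
\begin{enumerate}
\item We have $\Delta_U\in\cD_\cL(\Omega)$ and $j^*\Delta_U=0$.
\item For $b\in\Z$, the functor $\sigma_b=\pi_{\Omega_{<b}}j_*$ is a fully faithful right adjoint of $j^*:\cD_\cL(\Omega_{<b})\to\cT_\cL$.
\item For $a\in\Z$, each object of $\cT_\cL$ is the restriction of an object of $\cD_\cL(\Omega)$ in which only representations of degree at least $a$ occur.
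\end{enumerate}
\end{lemma}

\begin{proof}
Let $C\in\Dqc([Q/G])$, and suppose that $\Gamma_U(C)=0$ for all $U\in\Omega$ of sufficiently negative degree. Then $j^*C$ is right orthogonal to $\cT$. Indeed, locally on $S$ the complex $\Gamma_U(j_*j^*C)$ is computed by a \v Cech complex for the open sets $\{f\neq0\}$ with $f\in\cR_{>0}$ homogeneous. Its terms are colimits of the $\Gamma_{U(-n)}(C)$ as $n\to\infty$.

Locally on $S$, the object $\iota_*\Delta_U$ is pulled back from the fiber, so it lies in $\cD(\Omega)$. Its restriction to $X$ lies in $\cT\cap\cT^\perp=0$. This proves (1).

Let $E\in\cT_\cL$ and $U\in\Omega$. Then $\Gamma_U(\sigma_bE)$ equals $\Gamma_U(j_*E)$ if $\deg U<b$, and is zero otherwise. By Serre's theorems on $\op{Proj}_S\cR$, these form, locally on $S$, a bounded complex of $\cO_S\otimes\Lambda$-modules with finitely generated cohomology. Regularity makes it perfect, so $\sigma_bE\in\cD_\cL(\Omega_{<b})$. The first paragraph, applied to the direct image of the cone of $\sigma_bE\to j_*E$, shows that $j^*\sigma_bE\to E$ is an isomorphism. This proves (2).

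Choose $c>0$ such that $\cR_c$ generates $\cO(c)$ on $X$. The Koszul complex $\cO\to\cR_c^*(c)\to\wedge^2\cR_c^*(2c)\to\cdots$ is exact on $X$. Tensoring a lift of $E$ with the part of this complex after $\cO$ gives another lift, whose lowest degree is larger. Repeating this proves (3).
\end{proof}

\subsection{Homological Projective Duality}

A \emph{Lefschetz decomposition} of $\cT$ is a semi-orthogonal decomposition $\cT=\langle\cA_0,\cA_1(1),\dots\rangle$ given by a finite chain $\cA_0\supseteq\cA_1\supseteq\cdots$ of admissible subcategories.

Let $\cE$ be a locally free sheaf on $S$ with a map $\cE\to\cR_1$ which generates $\cO(1)$ on $X$. It defines $f:X\to\PP_S(\cE)$. Put $\check\PP=\PP_S(\cE^*)$. If we change the base from $S$ to $\check\PP$ and take $\cL=\cO_{\check\PP}(-1)\subset\cE$, then $X_\cL$ is the universal hyperplane section $\cX$. In this case we write $\cT_\cX$ for $\cT_\cL$. The corresponding category $\cY_\cL$ is $\cY_\cE$.

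\begin{definition}
A $\check\PP$-linear category $\cY$ is a \emph{homological projective dual} of $\cT$ if there is a $\check\PP$-linear fully faithful functor $\cY\to\cT_\cX$ which gives a semi-orthogonal decomposition
\[
\cT_\cX=\langle\cY,\ \cA_1(1)\boxtimes\Db(\check\PP),\ \cA_2(2)\boxtimes\Db(\check\PP),\dots\rangle.
\]
\end{definition}

When $X$ is a variety and $\cT=\Db(X)$, this is the definition used in \cite{BDFIK}. Our functors are composed of inclusions, restrictions, Koszul duality and inverses of equivalences. They are therefore linear at the enhanced level, as required in \cite{Per}.

\section{Homological Projective Duality and windows}

\subsection{Lefschetz decompositions and HPD from zonotopes}

A \emph{level function} on a window $\Omega$ is a map $\ell:\Omega\to\Z$ such that $\ell(U(1))=\ell(U)+1$, and $\ell(U)\le\ell(U')$ whenever $\Gamma_U(\cO(U'))\ne0$. For example, $\lfloor\deg U/d\rfloor$ is a level function. For a function $m:\Omega\to\Z_{\ge0}$ which is invariant under twisting, put
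\[
\Omega[m]=\{U\in\Omega:0\le\ell(U)<m(U)\}.
\]

\begin{definition}
A \emph{Lefschetz window} is such a triple $(\Omega,\ell,m)$, with $m\ge1$, which satisfies the following conditions when $S$ is a point.
\begin{itemize}
\item[(V)] If $U,U'\in\Omega$ and $\ell(U)-\ell(U')<m(U)$, then $\Hom(\cO(U),\RG_\cN\cO(U'))=0$.
\item[(F)] The bundles $\cO(U)$ with $U\in\Omega[m]$ generate $\cT$.
\end{itemize}
\end{definition}

Fix a maximal torus $T\subset H$ and a system of positive roots, with half-sum $\rho$ and Weyl group $W$. Choose a basis of $V$ consisting of eigenvectors for $T$ and $\lambda$, with $T$-weights $\beta_i$ and degrees $e_i$. Following \cite{SVdB}, we call $V$ \emph{quasi-symmetric for $H$} if the $\beta_i$ on each line through the origin sum to zero. For a real cocharacter $\nu$ of $T$, we write $V^{\nu\ge0}$, $V^{\nu<0}$, and so on for the corresponding sums of weight spaces, and we put
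\[
\mu_\nu=\sum_{\langle\nu,\beta_i\rangle\ge0}e_i.
\]
Thus $\mu_\nu\le\mu_0=\mu$.

For an irreducible representation $U$ of $G$, let $y(U)=\xi+\rho$, where $\xi$ is the highest weight of an irreducible constituent of $U|_H$. It is well defined up to the action of $N_G(T)$. A polytope $Z$ invariant under $N_G(T)$ defines a window $\Omega_Z=\{U:y(U)\in Z\}$. Fix any real weight $\delta$ invariant under $N_G(T)$, for instance $\delta=0$.

\begin{theorem}\label{thm:qs}
Assume that $V$ is quasi-symmetric for $H$, and let $Z=\delta+\frac12\sum_i[0,\beta_i]$. For $U\in\Omega_Z$ put
\[
h(U)=\min\{\mu_\nu:\nu\text{ attains its maximum on $Z$ at }y(U)\}.
\]
Let $\Theta=\{U\in\Omega_Z:0\le\deg U<h(U)\}$, let $\Omega$ be the set of twists of members of $\Theta$, and let $m(U)$ be the number of twists of $U$ in $\Theta$. Then $(\Omega,\lfloor\deg/d\rfloor,m)$ is a Lefschetz window with $\Omega[m]=\Theta$. The windows $\Omega$ and $\Omega_Z$ define the same category $\cT$. If $X$ has finite stabilizers, then $\cT=\Db(X)$.
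\end{theorem}

In general, $\cT$ is the noncommutative resolution of $\op{Proj}_S\cR$ given by the algebra of \cite[Theorem 1.6.1]{SVdB}. The second result turns any Lefschetz window into a duality.

\begin{theorem}\label{thm:hpd}
Let $V$ be arbitrary and let $(\Omega,\ell,m)$ be a Lefschetz window. Then $\Omega$ is regular. Put
\begin{align*}
\cA_i&=\langle\cO(U)\otimes\Db(S):\ell(U)=0,\ m(U)>i\rangle,\\
\cB_i&=\langle j_-^*\Delta_U\otimes\Db(S):\ell(U)=0,\ m(U)\le i\rangle.
\end{align*}
\begin{enumerate}
\item The bundles $\cO(U)$, $U\in\Omega[m]$, form a full strong exceptional collection in $\cT$ relative to $S$, and $\cT=\langle\cA_0,\cA_1(1),\dots\rangle$ is a Lefschetz decomposition.
\item The LG category $\cY_\cE$ is a homological projective dual of $\cT$ with respect to $f$ and this decomposition.
\item For every $\cL$ of rank $r$ there are semi-orthogonal decompositions with a common component,
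\begin{align*}
\cT_\cL&=\langle\cC_\cL,\ \cA_r(r),\ \cA_{r+1}(r+1),\dots\rangle,\\
\cY_\cL&=\langle\cB_{r-1}(r-1),\dots,\cB_1(1),\ \cC_\cL\rangle.
\end{align*}
Each term $\cA_i(i)$ or $\cB_i(i)$ here decomposes into copies of $\Db(S)$, one for each $U$ in its definition.
\end{enumerate}
\end{theorem}

On $\cY_\cL$ the twist $(1)$ is tensor product with $\cO_{\PP_S(\cL^*)}(-1)$, up to shift. For $\cL=\cE$ the section $X_\cL$ is empty, so $\cC_\cE=0$ and (3) gives the Lefschetz decomposition of the dual. If $m$ is constant and equal to $r$, then (3) is an equivalence $\cT_\cL\cong\cY_\cL$.

\begin{remark}\label{rem:efimov}
Some hypothesis on $V$ is necessary in Theorem \ref{thm:qs}. Efimov \cite{Ef} found smooth toric Fano varieties of Picard number three with no full exceptional collection of line bundles. They have the form $X$ with $G=\gm^3$. By Theorem \ref{thm:hpd}(1), they have no Lefschetz window with $\cT=\Db(X)$.
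\end{remark}

The third result is what we can prove with no hypothesis.

\begin{theorem}\label{thm:all}
Let $V$ be arbitrary, let $Z=\delta+\frac12\sum_i[-\beta_i,\beta_i]$, and let $\Omega=\Omega_Z$. This window is regular, and $\cT=\Db(X)$ if $X$ has finite stabilizers. For every $\cL$ of rank $r$ there is a category with two semi-orthogonal decompositions
\[
\langle\cT_\cL,\ \cK_\cL\rangle=\langle\cY_\cL,\ \{\cO_\cL(U)\otimes\Db(S)\}_{U\in\Omega_{[rd,\mu)}}\rangle.
\]
Here $\cK_\cL$ is a semi-orthogonal component of a category which decomposes into finitely many copies of $\Db(S)$. In particular, $\cY_\cL=\langle\cT_\cL,\cK_\cL\rangle$ when $rd\ge\mu$.
\end{theorem}

The proofs need two facts about the fiber: a description of local cohomology along $\cN$, and a bound on the resolutions of the $\Delta_U$. In Sections \ref{sec:loc} and \ref{sec:simple}, which establish them, $S$ is a point and $\cL=0$.

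In the proofs in those two sections we may also take $G=H\times\gm$, with $\chi$ the projection. Indeed, pullback along $H\times\gm\to G$, $(g,t)\mapsto g\lambda(t)$, is injective on morphisms in the derived category, and it preserves $\cN$, degrees and the function $h$. It commutes with $\pi_{\Omega_Z}$, because the kernel of this projector is defined by the absence of certain representations of $H$ from the cohomology modules.

\subsection{Local cohomology along the null cone}\label{sec:loc}

We reduce to the torus by means of the sign representation of $W$, in the spirit of \cite{ES}. The group $W$ acts on $H/T$ on the right.

\begin{lemma}\label{lem:sign}
Let a connected reductive group $H$ act on a smooth projective variety with an ample rational linearization. For a point $x$, put
\[
O_x=\{gT\in H/T: g^{-1}x\text{ is semistable for }T\}.
\]
If $x$ is unstable for $H$, then the sign representation does not appear in $\op{H}^*_c(O_x)$ or in $\op{H}^*(O_x)$.
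\end{lemma}

\begin{proof}
The two assertions are Poincar\'e dual. Let $B\supset T$ be a Borel subgroup and $n=\dim H/B$. The map $H/T\to H/B$ is an $\mathbb A^n$-bundle. The sign representation appears once in $\op{H}^*(H/T)$, in the top degree $2n$. Hence $\op{H}^*_c(H/T)^{\op{sgn}}=\op{H}^{2n}_c(H/T)$ is a line, and it restricts isomorphically to each fiber. Put $Y_x=(H/T)\setminus O_x$. By the Hilbert--Mumford criterion, $Y_x$ contains a fiber. So $\op{H}^*_c(H/T)^{\op{sgn}}\to\op{H}^*_c(Y_x)^{\op{sgn}}$ is injective, and it suffices to show that the target is a line. We use induction on $\dim H$.

Recall the stratification of \cite[\S\S12--13]{Ki}. For a nonzero rational cocharacter $\gamma$ of $T$ there are a parabolic subgroup $P$ with Levi subgroup $L$, a union $F_\gamma$ of fixed components, and a $P$-stable attracting set $p_\gamma:A_\gamma\to F_\gamma$. The variety $F_\gamma$ carries a shifted linearization for $L/\gamma(\gm)$. The unstable strata for $T$ are the preimages under $p_\gamma$ of the loci semistable for the torus, and they are ordered by $|\gamma|$. The unstable strata for $H$ are the varieties $H\times_Pp_\gamma^{-1}(F_\gamma^{\op{ss}})$, for dominant $\gamma$.

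The strata for $T$ cut $Y_x$ into finitely many pieces $Y_{x,\gamma}$, which $W$ permutes. The orbit of a dominant $\gamma$ contributes the sign part of $\op{H}^*_c(Y_{x,\gamma})$ for the Weyl group of $L$. Consider the map $Y_{x,\gamma}\to H/P$. Its fiber over $gP$ is empty unless $g^{-1}x\in A_\gamma$. In that case it is the product of the unipotent radical of $P$ with $O_z\subset L/T$, where $z=p_\gamma(g^{-1}x)$. By induction, the sign part of the compactly supported cohomology of this fiber vanishes if $z\notin F_\gamma^{\op{ss}}$. Otherwise $O_z=L/T$, and the sign part is a line. The description of the strata for $H$ shows that the second case arises for exactly one dominant $\gamma$ and exactly one point $gP$. Base change for direct images with compact support now shows that $\op{H}^*_c(Y_x)^{\op{sgn}}$ is a line.
\end{proof}

For a $G$-stable closed subset $Y\subset H/T\times V$, let $K(Y)\in\Dqc([V/G])$ be the direct image on $V$ of the relative de Rham complex of $\RG_Y\cO$. We compute these objects using one resolution of $\cO$ by weakly $(G\times W)$-equivariant $D$-modules which are acyclic for these local cohomology functors. Since $G$ is connected and reductive, for a $G$-stable closed subset $V'\subset V$ we have
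\begin{equation}\label{eq:product}
K(H/T\times V')\cong\op{H}^*(H/T)\otimes\RG_{V'}\cO_V.
\end{equation}
Put $Y_\nu=\{(gT,x):g^{-1}x\in V^{\nu<0}\}$ and $K_\nu=K(Y_\nu)$.

\begin{proposition}\label{prop:dev}
The object $\RG_\cN\cO_V$ lies in the thick subcategory of $\Dqc([V/G])$ generated by the $K_\nu$.
\end{proposition}

\begin{proof}
Let $Y=\bigcup_\nu Y_\nu$. It is $W$-stable and is contained in $H/T\times\cN$. The cone of $K(Y)\to K(H/T\times\cN)$ is a bounded holonomic complex on $V$. By base change, its derived fiber at $x\in\cN$ is the de Rham cohomology of $O_x$, taken for the action on the projective space of lines in $V$, with $O_0=\emptyset$. Its other fibers vanish. By Lemma \ref{lem:sign}, all fibers of the sign part of the cone vanish, and a holonomic complex with this property is zero. By \eqref{eq:product}, a shift of $\RG_\cN\cO_V$ is therefore a direct summand of $K(Y)$.

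The hyperplanes $\beta_i^\perp$ divide the space of real cocharacters into relatively open cones $\tau$. The set $Y_\nu=Y_\tau$ depends only on the cone containing $\nu$, and it shrinks on passing to a face. With $t=\dim T$, the cellular boundary maps give a complex of Zariski sheaves
\[
0\to\C_Y\to\bigoplus_{\dim\tau=t}\C_{Y_\tau}\to\bigoplus_{\dim\tau=t-1}\C_{Y_\tau}\to\cdots.
\]
At $(gT,x)\in Y$, its stalk is the Borel--Moore chain complex of the nonempty open convex cone $\{\nu:g^{-1}x\in V^{\nu<0}\}$, augmented by the fundamental class. So the complex is exact. It follows that the corresponding equivariant complex of local cohomology objects resolves $\RG_Y\cO$ by sums of the $\RG_{Y_\tau}\cO$. Hence $K(Y)$ is an iterated extension of shifts of the $K_\nu$.
\end{proof}

\begin{proposition}\label{prop:van}
In the setting of Theorem \ref{thm:qs}, let $U,U'\in\Omega_Z$. If $\deg U-\deg U'<h(U)$, then $\Hom(\cO(U),\RG_\cN\cO(U'))=0$.
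\end{proposition}

\begin{proof}
Write $\nu^+$ for the dominant conjugate of $\nu$. By Proposition \ref{prop:dev}, it suffices to prove the following statement.
\begin{quote}
$(\dagger)$ If $\Hom(\cO(U),U'\otimes K_\nu)\ne0$, then $\nu^+$ is maximal on $Z$ at $y(U)$, the cocharacter $(-\nu)^+$ is maximal on $Z$ at $y(U')$, and $\deg U-\deg U'\ge\mu_\nu$.
\end{quote}
We have $[(H/T\times V)/G]=[V/T\times\gm]$. Filtering the de Rham complex by its terms, we find a nonzero $(T\times\gm)$-invariant vector in
\[
U^*\otimes U'\otimes\wedge^\bullet(\mathfrak h/\mathfrak t)^*\otimes M_\nu,\qquad
M_\nu=\Sym(V^{\nu<0})^*\otimes\det V^{\nu\ge0}\otimes\Sym V^{\nu\ge0}.
\]
Here $M_\nu$ is the local cohomology of $\cO_V$ along $V^{\nu<0}$.

Let $a$ and $b$ be the sums of the positive $\nu$-weights of $V$ and of $\mathfrak h$. Both are unchanged if $\nu$ is replaced by $-\nu$. Let $\xi$ be the highest weight of $U$. Every $\nu$-weight of $U$ is at most
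\[
\langle\nu^+,\xi\rangle=\langle\nu^+,y(U)\rangle-\tfrac b2\ \le\ \langle\nu,\delta\rangle+\tfrac{a-b}2.
\]
In the same way, every $\nu$-weight of $U'$ is at least $\langle\nu,\delta\rangle-\frac{a-b}2$. The $\nu$-weights of $\wedge^\bullet(\mathfrak h/\mathfrak t)^*$ are at least $-b$, and those of $M_\nu$ are at least $a$. The resulting lower bounds for the four factors add up to zero, so each is attained by the invariant vector. This gives the two maximality assertions. The part of $M_\nu$ of weight $a$ is $\det V^{\nu\ge0}\otimes\Sym V^{\nu=0}$. Its degrees are at least $\mu_\nu$, which gives the last assertion.
\end{proof}

\subsection{Resolutions of the simple modules}\label{sec:simple}

Let $\nu$ be a dominant real cocharacter of $T$. Let $P\subset G$ be the parabolic subgroup with Lie algebra $\mathfrak g^{\nu\le0}$, and let $L$ be its Levi subgroup. Pulling back and pushing forward along
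\[
[V^{\nu=0}/L]\longleftarrow[V^{\nu\le0}/P]\longrightarrow[V/G]
\]
defines a functor $I_\nu:\Db([V^{\nu=0}/L])\to\Db([V/G])$. For a set $J$ of indices, put $\beta_J=\sum_{i\in J}\beta_i$. The next lemma and proposition are versions of results in \cite{SVdB}; compare also \cite{BPT}.

\begin{lemma}\label{lem:ind}
\begin{enumerate}
\item Let $U$ be the irreducible representation of $L$ with highest weight $\xi$ and degree $e$. Then $I_\nu\cO(U)$ is an iterated extension of objects indexed by the subsets $J\subset\{i:\langle\nu,\beta_i\rangle>0\}$. The object indexed by $J$ is zero if $\xi+\rho-\beta_J$ is singular. Otherwise it is a shift of $\cO(U_J)$, where $y(U_J)$ is conjugate to $\xi+\rho-\beta_J$ and $\deg U_J=e-\sum_{i\in J}e_i$.
\item Let $A$ have pure $\nu$-weight $c$, and let $U'$ be a representation of $G$ whose $\nu$-weights are at most $c$. Then $\Hom(\cO(U'),I_\nu A)=\Hom(\cO(U'^{\,\nu=c}),A)$.
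\end{enumerate}
\end{lemma}

\begin{proof}
The object in (1) is induced from $\cO_{V^{\nu\le0}}\otimes\xi$, which is equivariant for the Borel subgroup with negative roots. Take the Koszul resolution, filter its terms by characters, and apply the Borel--Weil--Bott theorem.

By adjunction, the left side of (2) is computed by the $L$-invariants in the Chevalley--Eilenberg complex $\wedge^\bullet(\mathfrak g^{\nu<0})^*\otimes\Sym(V^{\nu<0})^*\otimes U'^*\otimes A$. The first two factors have positive $\nu$-weights apart from the constants, and $U'^*\otimes A$ has nonnegative weights. So only $(U'^{\,\nu=c})^*\otimes A$ contributes.
\end{proof}

The polytopes in Theorems \ref{thm:qs} and \ref{thm:all} both have the following property:
\begin{equation}\label{eq:star}
\text{if $\nu$ is maximal on $Z$ at $z$ and $J\subset\{i:\langle\nu,\beta_i\rangle>0\}$, then $z-\beta_J\in Z$.}
\end{equation}
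For the second polytope this is immediate. By quasi-symmetry, the first is $\delta+\sum_l[-b_l/2,b_l/2]$, where $l$ runs over the lines containing nonzero weights and $b_l$ is the sum of the weights on one half of $l$. If $\nu$ is positive on $b_l$, then the contribution of $l$ to $z$ is the endpoint $b_l/2$, and \eqref{eq:star} follows.

\begin{proposition}\label{prop:reg}
If $Z$ satisfies \eqref{eq:star}, then $\Omega_Z$ is regular. If moreover $X$ has finite stabilizers, then $j^*\pi_{\Omega_Z}A\cong j^*A$ for all $A\in\Db([V/G])$.
\end{proposition}

\begin{proof}
Identify weights and cocharacters by a $W$-invariant inner product. Let $U\notin\Omega_Z$ and $y=y(U)$. Let $z$ be the point of $Z$ nearest to $y$, and put $\nu=y-z\ne0$. Then $\nu$ is maximal on $Z$ at $z$. Comparing $z$ with its reflection in a positive root $\alpha$ gives $(\nu,\alpha)(z,\alpha)\ge0$. Since $(y,\alpha)>0$, it follows that $\nu$ is dominant.

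Let $U_\nu$ be the top $\nu$-weight space of $U$, and put $C_U=I_\nu\cO(U_\nu)$. By Lemma \ref{lem:ind}(2), $\pi_{\Omega_Z}C_U=0$. By Lemma \ref{lem:ind}(1), $C_U$ is built from one copy of $\cO(U)$ and shifts of the $\cO(U_J)$ with $J\ne\emptyset$. By \eqref{eq:star}, the distance from $y-\beta_J$ to $Z$ is at most $|\nu|$. Equality would make $z-\beta_J$ the nearest point, which is impossible because $\nu$ is not maximal there. Induction on the distance shows that $\cD(\Omega_Z)$ and the $C_U$ generate $\Db([V/G])$ as a triangulated category. Hence $\pi_{\Omega_Z}$ maps $\Db([V/G])$ to $\cD(\Omega_Z)$, and the window is regular.

For the last assertion it suffices to show that $j^*C_U=0$. Replace $\nu$ by a nonzero integral cocharacter with the same signs on all weights and roots. If $x\in V^{\nu\le0}$ were semistable, then $\lim_{t\to\infty}\nu(t)x$ would be semistable too, since $H$-invariant functions take the same values on it. This limit has an infinite stabilizer. So $V^{\nu\le0}\subset\cN$, and $C_U$ is supported on $\cN$.
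\end{proof}

This algorithm terminates, but it may lower degrees much further than the minimal resolution does. The following bound is the main step.

\begin{proposition}\label{prop:bound}
In the setting of Theorem \ref{thm:qs}, consider the window $\Omega_Z$. If $U'$ occurs in $\Delta_U$, then $\deg U-\deg U'\le h(U)$.
\end{proposition}

\begin{proof}
We use induction on $\dim V$, for all $H$ and $\delta$ at once. Call $U$ \emph{interior} if every $\nu$ which is maximal on $Z$ at $y(U)$ satisfies $V^{\nu=0}=V$.

\emph{Step 1. If $\nu$ is maximal on $Z$ at $y(U)$ and $V^{\nu=0}\ne V$, then $\deg U-\deg U'\le\mu_\nu$.}

Since $y(U)$ is strictly dominant and $Z$ is $W$-invariant, $\nu$ is dominant. The face of $Z$ on which $\nu$ is maximal is
\[
F=\delta+\tfrac12\sum_{\langle\nu,\beta_i\rangle>0}\beta_i+\tfrac12\sum_{\langle\nu,\beta_i\rangle=0}[0,\beta_i].
\]
Let $\rho_L$ be the half-sum of the positive roots of $L$. Then $F-\rho+\rho_L$ is a polytope of the kind in Theorem \ref{thm:qs} for $L$ and the quasi-symmetric representation $V^{\nu=0}$. Its window consists of the representations whose highest weight $\xi$ satisfies $\xi+\rho\in F$. They all have the same $\nu$-weight $c$, and $c$ bounds the $\nu$-weights of every member of $\Omega_Z$. This window contains $U^{\nu=c}$. Let $\Delta'$ be the corresponding simple module. By induction, the representations occurring in $\Delta'$ have degree at least $\deg U-\deg\det V^{\nu=0}$.

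By Lemma \ref{lem:ind}(1) and \eqref{eq:star}, the object $I_\nu\Delta'$ lies in $\cD(\Omega_Z)$, and the representations occurring in it have degree at least $\deg U-\mu_\nu$. For $U''\in\Omega_Z$, the space $U''^{\,\nu=c}$ is either zero, or a member of the window for $L$ with the same highest weight and degree as $U''$. By Lemma \ref{lem:ind}(2), $\Gamma_{U''}(I_\nu\Delta')$ is $\C$ for $U''=U$ and is zero otherwise. Hence $I_\nu\Delta'\cong\Delta_U$, which proves Step 1.

\emph{Step 2. In all cases $\deg U-\deg U'\le\mu$.}

We may assume that $U'$ has the lowest degree among the representations occurring in $\Delta_U$.

Suppose that $U'$ is not interior. Dualizing vector bundles identifies graded $\Lambda^{\op{op}}$-modules with graded modules over the algebra of the window $\Omega_{-Z}$, and $-Z$ is the polytope attached to $-\delta$. The multiplicity of $\cO(U')$ in the minimal resolution of $\Delta_U$ is the dimension of $\op{Tor}^\Lambda$ between a simple right module and a simple left module. Computing it by resolving the other argument shows that $U^*$ occurs in $\Delta_{U'^*}$. The representation $U'^*$ is not interior, so Step 1 for $-\delta$ gives $\deg U'^*-\deg U^*\le\mu$, as required.

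Suppose that $U'$ is interior. Since its degree is lowest, $\Hom(\Delta_U,\cO(U'))$ is dual to $(\Delta_U)_{U'}$ and so is nonzero. Since $j^*\Delta_U=0$, it equals $\Hom(\Delta_U,\RG_\cN\cO(U'))$. By Proposition \ref{prop:dev}, there is a $\nu$ with $\Hom(\Delta_U,U'\otimes K_\nu)\ne0$. Apply $(\dagger)$ to the terms of the resolution of $\Delta_U$. It shows that $(-\nu)^+$ is maximal at $y(U')$, and hence $V^{\nu<0}=0$. By \eqref{eq:product}, we get $\Hom(\Delta_U,\RG_{\{0\}}\cO(U'))\ne0$. By graded local duality on $V$, this space is dual, up to shift, to $\Gamma_{U'\otimes\det V}(\Delta_U)$. The character $\det V$ is trivial on $H$, so $U'\otimes\det V\in\Omega_Z$. Therefore $U\cong U'\otimes\det V$, and $\deg U-\deg U'=\mu$.

If $V^{\nu=0}=V$, then $\mu_\nu=\mu$. So the two steps cover every $\nu$ in the definition of $h(U)$.
\end{proof}

\begin{proposition}\label{prop:bigbound}
For the window of Theorem \ref{thm:all}, if $U'$ occurs in $\Delta_U$, then $\deg U-\deg U'\le\mu$.
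\end{proposition}

\begin{proof}
The polytope is that of Theorem \ref{thm:qs} for the representation $V\oplus V^*$ of $H$. Let $\widetilde\Lambda$ be the $H$-equivariant endomorphism algebra on $V\oplus V^*$ of the sum of the bundles attached to the finitely many irreducible representations of $H$ in this polytope. It is bigraded by the $\lambda$-degree along $V$ and the polynomial degree along $V^*$, both taken nonnegative. Its part of second degree zero is the corresponding algebra for $V$. So the minimal resolution of a simple module for $V$ is the part of second degree zero of its minimal resolution over $\widetilde\Lambda$.

Consider a generator of bidegree $(e,0)$ in this resolution, with the simple module in bidegree $(0,0)$. Let $\gm$ act on $V$ through $\lambda^c$ and on $V^*$ with weight one. Proposition \ref{prop:bound} gives $ce\le c\mu+\dim V$. Taking $c>\dim V$ gives $e\le\mu$.
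\end{proof}

\subsection{Proofs of the theorems}

We return to general $G$, $S$ and $\cL$.

\begin{proof}[Proof of Theorem \ref{thm:qs}]
The function $h$ is invariant under twisting. So for $U\in\Omega$, the inequality $\ell(U)<m(U)$ is equivalent to $\deg U<h(U)$, and $\Omega[m]=\Theta$. To check (V), twist so that $\ell(U')=0$. Then $\deg U'\ge0$ and $\deg U<h(U)$, and Proposition \ref{prop:van} applies.

The window $\Omega_Z$ is regular by Proposition \ref{prop:reg}. Let $U\in\Omega_Z$ with $\deg U\ge h(U)$. Since $j^*\Delta_U=0$, Proposition \ref{prop:bound} expresses $j^*\cO(U)$ through the $j^*\cO(U')$ with $U'\in\Omega_Z$ and $0\le\deg U'<\deg U$. By induction, $\Theta$ generates all members of $\Omega_Z$ of nonnegative degree. By Lemma \ref{lem:lift}(3), it generates the whole category $\cT$ of $\Omega_Z$. This proves (F) and the equality of the two categories.

If the stabilizers are finite, Proposition \ref{prop:reg}, applied locally on $S$, gives $j^*\pi_{\Omega_Z}\cO(U)\cong j^*\cO(U)$ for every irreducible $U$. Hence $\cT=\Db(X)$.
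\end{proof}

Now fix any window $\Omega$ with a level function. Choose a total order on $\Omega$ which refines the lexicographic order on $(\ell,\deg)$. Then $\Gamma_U(\cO(U'))=0$ for $U>U'$. The largest representation occurring in $\cO_\cL(U)$ or in $\Delta_U$ is $U$, with multiplicity $\cO_S$. Each level contains finitely many representations. For $A\in\cD_\cL(\Omega)$ and $F\in\Db(S)$ we have
\begin{align}
\Hom(\cO_\cL(U)\otimes F,A)&=\Hom_S(F,A_U)&&\text{if no $U'>U$ occurs in $A$},\label{eq:P}\\
\Hom(A,\Delta_U\otimes F)&=\Hom_S(A_U,F)&&\text{if no $U(n)$ with $n\ge1$ occurs in $A$}.\label{eq:D}
\end{align}
The first formula follows from adjunction, since $\Gamma_U(A)=A_U$. For $\cL=0$ the second holds without any condition, by the definition of $\Delta_U$. The general case then follows from Lemma \ref{lem:bar}. Under the respective conditions, the identity of $A_U$ gives maps
\begin{equation}\label{eq:maps}
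\cO_\cL(U)\otimes A_U\to A,\qquad A\to\Delta_U\otimes A_U.
\end{equation}
Taking the cone of either map removes $U$ and introduces only smaller representations.

\begin{proposition}\label{prop:minus}
\begin{enumerate}
\item For every twist-invariant $m\ge0$ there is a semi-orthogonal decomposition, with $U$ in increasing order,
\[
\cD_\cL(\Omega[m])=\big\langle\cD_\cL(\Omega[\min(m,r)]),\ \{\cO_\cL(U)\otimes\Db(S)\}_{r\le\ell(U)<m(U)}\big\rangle.
\]
\item The functor $j_-^*:\cD_\cL(\Omega[r])\to\cY_\cL$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), formula \eqref{eq:P} gives semi-orthogonality and shows that each $\cO_\cL(U)\otimes\Db(S)$ is a copy of $\Db(S)$. Let $U$ be the largest representation occurring in $A\in\cD_\cL(\Omega[m])$. If $\ell(U)\ge r$, then $U,\dots,U(-r)$ all lie in $\Omega[m]$, and we replace $A$ by the cone of the first map in \eqref{eq:maps}. After finitely many steps all levels are less than $r$.

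For (2), let $A,B\in\cD_\cL(\Omega[r])$ and regard them as factorizations on $\widetilde Q$. Their complex of morphisms with support on $Q$ has an exhaustive filtration by order of pole. Up to shift, the graded pieces are
\[
\Hom(\iota_*A,\ \iota_*B(-r-n)\otimes\det\cL\otimes\Sym^n\cL),\qquad n\ge0.
\]
They vanish, because the source has nonnegative levels and the target has negative levels. So $j_-^*$ is fully faithful on $\cD_\cL(\Omega[r])$.

For any factorization $A$ on $\widetilde Q$, consider its restriction to $\op{Tot}(\cL)$. Since $\Omega$ is stable under twisting, this restriction splits as $A'\oplus A''$, where $A'$ is the sum of the isotypic components in $\Omega$. We have $A\in\cD_\cL(\Omega)$ if and only if $A''=0$, and $j_-^*A\in\cY_\cL$ if and only if $j_-^*A''=0$. In particular, $j_-^*$ maps $\cD_\cL(\Omega)$ into $\cY_\cL$.

Conversely, lift an object of $\cY_\cL$ to some $A$ by Theorem \ref{thm:bfk}. The same theorem for $V=0$ shows that $A''=0$, so $A\in\cD_\cL(\Omega)$. The Koszul complex $\wedge^r\cL^*(r)\to\dots\to\cL^*(1)\to\cO$ is exact away from $Q$. Using it as in Lemma \ref{lem:lift}(3), we can arrange that $A\in\cD_\cL(\Omega[c])$ for some constant $c\ge r$. Since $j_-^*\cO_\cL(U)=0$, part (1) gives a lift in $\cD_\cL(\Omega[r])$.
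\end{proof}

\begin{lemma}\label{lem:G}
A Lefschetz window is regular, and every representation occurring in $\Delta_U$ has level at least $\ell(U)-m(U)$.
\end{lemma}

\begin{proof}
We may take $S$ to be a point and $\cL=0$. By twisting, it suffices to show that if $\ell(U)\ge m(U)$, then $\Delta_U$ has a finite resolution with nonnegative levels. We use induction on such $U$.

Mutate $\cO(U)$ through the members of $\Omega[m]$ smaller than $U$. This gives a triangle $A\to\cO(U)\to C$, where $A$ is built from those members and $C$ is right orthogonal to all of $\Omega[m]$. The levels in $C$ are nonnegative. So (V) gives
\[
\Gamma_{U'}(C)=\Hom_X(j^*\cO(U'),j^*C)\qquad\text{whenever }\ell(U')<m(U').
\]
By (F), it follows first that $j^*C=0$, and then that $\Gamma_{U'}(C)=0$ for all these $U'$. Also $\Gamma_U(C)=\C$, and $\Gamma_{U'}(C)=0$ for $U'>U$. Thus $C$ is a finite iterated extension of one copy of $\Delta_U$ and of shifts of the $\Delta_{U'}$ with $U'<U$ and $\ell(U')\ge m(U')$. The induction hypothesis completes the proof.
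\end{proof}

\begin{proposition}\label{prop:plus}
Let $(\Omega,\ell,m)$ be a Lefschetz window.
\begin{enumerate}
\item For every integer $c\ge0$ there is a semi-orthogonal decomposition, with $U$ in decreasing order,
\[
\cD_\cL(\Omega[c])=\big\langle\{\Delta_U\otimes\Db(S)\}_{m(U)\le\ell(U)<c},\ \cD_\cL(\Omega[\min(m,c)])\big\rangle.
\]
\item The functor $j^*:\cD_\cL(\Omega[m])\to\cT_\cL$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
The listed $\Delta_U$ lie in $\cD_\cL(\Omega[c])$ by Lemma \ref{lem:G}. Formula \eqref{eq:D} gives semi-orthogonality and shows that each gives a copy of $\Db(S)$. Given $A$, take the largest $U$ occurring in it with $\ell(U)\ge m(U)$. No $U(n)$ with $n\ge1$ occurs, so we may replace $A$ by the fiber of the second map in \eqref{eq:maps}. After finitely many steps we reach $\cD_\cL(\Omega[\min(m,c)])$. This proves (1).

Let $A,B\in\cD_\cL(\Omega[m])$. Condition (V), applied locally on $S$, shows that
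\[
\Hom(\iota_*A(-n)\otimes F,\RG_\cN\iota_*B)=0\qquad\text{for all $n\ge0$ and $F\in\Db(S)$.}
\]
By Lemma \ref{lem:bar}, $\Hom(A,\RG_\cN B)=0$, so $j^*$ is fully faithful. By Lemma \ref{lem:lift}(3), each object of $\cT_\cL$ lifts to some $\cD_\cL(\Omega[c])$. Since $j^*\Delta_U=0$, part (1) gives a lift in $\cD_\cL(\Omega[m])$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hpd}]
Regularity is Lemma \ref{lem:G}. Put $\cC_\cL=\cD_\cL(\Omega[\min(m,r)])$. Propositions \ref{prop:plus}(2) and \ref{prop:minus}(1) give the first decomposition in (3). Propositions \ref{prop:minus}(2) and \ref{prop:plus}(1), with $c=r$, give the second.

Part (1) is the case $\cL=0$. The collection is strong, and its blocks are admissible, because the relative morphism complexes are the vector bundles $\Gamma_U(\cO(U'))$.

For (2), change the base to $\check\PP$ and take $\cL=\cO_{\check\PP}(-1)$. Then $r=1\le m$, so $\cC_\cL\cong\cY_\cE$. The first decomposition in (3) is now the required one. All the functors used are linear over the base $\check\PP$.
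\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
The first assertions follow from Proposition \ref{prop:reg}, as before. Put $b=\max(\mu,rd)$ and $\cW=\cD_\cL(\Omega_{[0,b)})$. Proposition \ref{prop:minus}, with $\ell=\lfloor\deg/d\rfloor$, gives the decomposition of $\cW$ that involves $\cY_\cL$.

We claim that $\sigma_b(\cT_\cL)\subset\cW$. Let $U\in\Omega_{<0}$. Let $\nabla_U$ be the dual on $Q$ of the object $\Delta_{U^*}$ for the window $\Omega_{-Z}$. Then $\Hom(\nabla_U\otimes F,A)=\Hom_S(F,A_U)$ for all $A\in\cD(\Omega)$, and $j^*\nabla_U=0$. By Proposition \ref{prop:bigbound}, the degrees occurring in $\nabla_U$ are at most $\deg U+\mu<b$. Hence, for $E\in\cT_\cL$,
\[
\Hom(\nabla_U\otimes F,\iota_*\sigma_bE)=\Hom(j^*\nabla_U\otimes F,\iota_*E)=0.
\]
So $U$ does not occur in $\sigma_bE$, which proves the claim. By Lemma \ref{lem:lift}(2), we get $\cW=\langle\sigma_b(\cT_\cL),\cK_\cL\rangle$, where $\cK_\cL$ is the kernel of $j^*$ on $\cW$.

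It remains to describe $\cK_\cL$. By Serre's theorem, there is a $c$ such that $\Gamma_U(\RG_\cN\cO(U'))=0$ for all $U'\in\Omega_{[0,b)}$ and $U\in\Omega_{<-c}$. So for $A\in\cK_\cL$ and $U\in\Omega$, we have $\Gamma_U(A)=0$ unless $U\in\Omega_{[-c,b)}$. Applying the second map in \eqref{eq:maps} repeatedly to the largest representation that occurs, we find
\[
\cK_\cL\subset\langle\Delta_U\otimes\Db(S):U\in\Omega_{[-c,b)}\rangle\subset\cD_\cL(\Omega_{<b}).
\]
Since $\cK_\cL$ is right admissible in $\cW$, it suffices to show that $\cW$ is right admissible in $\cD_\cL(\Omega_{<b})$. For $U\in\Omega_{<0}$, the category $\iota^!\cO(U)\otimes\Db(S)$ is right orthogonal to $\cW$. The representations occurring in $\iota^!\cO(U)$ are $U,U(1),\dots,U(r)$, and they lie in $\Omega_{<b}$. If such a $U$ is the smallest representation occurring in $A$, then the projection $\iota_*A\to\cO(U)\otimes A_U$ gives a map $A\to\iota^!\cO(U)\otimes A_U$. Taking its fiber removes $U$ and introduces only larger representations. After finitely many steps we reach $\cW$, as required.
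\end{proof}

\section{Homological Projective Duality for quotients by reductive groups}

We first record the form that the results take for quotients of projective space.

\begin{theorem-section}
Let $H$ be a connected semisimple group. Let $V$ be a self-dual representation of $H$; this is no restriction if $H$ has no simple factor of type $A_n$ $(n\ge2)$, $D_{2n+1}$ or $E_6$. Let $X$ be the quotient stack by $H$ of the semistable lines in $V$. Take any $d$ for which the space $\cE$ of invariants of degree $d$ cuts out the null cone.

Then the category $\cT$ of Theorem \ref{thm:qs} has a full strong Lefschetz exceptional collection for the map to $\PP(\cE)$. Its homological projective dual is the grade-restricted subcategory $\cY_\cE$ of the LG model $([V\times\PP(\cE^*)/H\times\gm],w)$, where $w$ is the universal invariant of degree $d$.
\end{theorem-section}

\begin{proof}
Apply Theorems \ref{thm:qs} and \ref{thm:hpd} to $G=H\times\gm$ and $\chi(g,t)=t^d$.
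\end{proof}

In the examples we take $\delta=0$.

\begin{example-section}
Let $G=\gm$ act by dilation. Then $h=\dim V$, and we recover the relative Veronese duality of \cite{BDFIK}, in which the grade restriction is vacuous. If $d>\dim V$, the restriction allows only the weights congruent to $0,\dots,\dim V-1$ modulo $d$.
\end{example-section}

\begin{example-section}
Let $H$ be any semisimple group and $V=\mathfrak h^{\oplus n}$. For $H=\op{PGL}_k$, the quotient parametrizes $n$-tuples of matrices up to conjugation and scaling. The polytope $Z$ is the convex hull of the orbit of $n\rho$. So $\Omega_Z$ is given by the highest weights $\xi$ for which $(n-1)\rho-\xi$ is a nonnegative real combination of simple roots. We have $h=n\dim P$, where $P\subset H$ is the parabolic subgroup whose Levi subgroup has the simple roots appearing in this combination. For $n=1$ we get $\xi=0$, and $h$ is the dimension of a Borel subgroup. This is the sum of the degrees of the basic invariants, as it must be for the weighted projective space $\op{Proj}\C[\mathfrak h]^H$.
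\end{example-section}

\begin{example-section}
Let $H=G_2$ act on $n\ge3$ copies of the seven-dimensional representation, whose highest weight is $\omega_1$. Then $Z$ is the convex hull of the orbit of $n\omega_1$, and $\Omega_Z$ is given by the weights $a\omega_1+b\omega_2$ with $a+2b\le n-3$. We have $h=5n$ when equality holds, and $h=7n$ otherwise.
\end{example-section}

\begin{example-section}
Let $G=\op{GSp}_{2s}$ act on $n\ge2s$ copies of $\C^{2s}$, with $\chi$ the similitude character. This is the Pfaffian setting of \cite{RS}. The window is given by the partitions $\xi$ with at most $s$ rows and $\xi_1\le n/2-s$. We have $h=(2s-1)n$ when equality holds, and $h=2sn$ otherwise. For $s=1$ the quotient is $\op{Gr}(2,n)$.
\end{example-section}

\begin{example-section}
Theorem \ref{thm:hpd} also applies beyond the quasi-symmetric case. Let $G=\op{GL}_k$, $V=(\C^k)^{\oplus n}$ and $\chi=\det$, so that $X$ is a Grassmannian bundle with its Pl\"ucker polarization. Index representations by their highest weights $a_1\ge\dots\ge a_k$, and put
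\[
\Omega=\{a:a_1-a_k\le n-k\},\qquad \ell(a)=a_k,\qquad m(a)=n-k+1-(a_1-a_k).
\]
By Pieri's rule, $\ell$ is a level function. The set $\Omega[m]$ is Kapranov's collection \cite{Ka}, so (F) holds.

If $\ell(a)-\ell(b)<m(a)$, then each constituent $c$ of $a^*\otimes b$ has $c_k\ge b_k-a_1\ge k-n$. By Bott's theorem, the cohomology of $\cO(c)$ on $\op{Gr}(k,n)$ is zero if $c_k<0$, and otherwise it is the corresponding Schur module of $\C^n$, in degree zero. By Cauchy's formula the same is true on $[V/G]$. Restriction of sections is injective, so (V) holds.

Hence the homological projective dual of $\op{Gr}(k,n)$ for this decomposition is the category of factorizations of the universal Pl\"ucker form whose weights satisfy $a_1-a_k\le n-k$. This is a dual of the form proposed in \cite{CGR}.
\end{example-section}

\begin{thebibliography}{BDFIK}

\bibitem[ADS]{ADS} N. Addington, W. Donovan, E. Segal, \emph{The Pfaffian--Grassmannian equivalence revisited}, Algebr. Geom. 2 (2015).

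\bibitem[BDFIK]{BDFIK} M. Ballard, D. Deliu, D. Favero, M. U. Isik, L. Katzarkov, \emph{Homological projective duality via variation of geometric invariant theory quotients}, arXiv:1306.3957.

\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{Variation of geometric invariant theory quotients and derived categories}, J. Reine Angew. Math. 746 (2019).

\bibitem[BH]{BH} L. Borisov, Z. Hua, \emph{On the conjecture of King for smooth toric Deligne--Mumford stacks}, Adv. Math. 221 (2009).

\bibitem[BPT]{BPT} C. Bu, T. P\u adurariu, Y. Toda, \emph{Semiorthogonal decompositions for stacks}, arXiv:2605.25976.

\bibitem[CGR]{CGR} Z. Chen, J. Guo, M. Romo, \emph{A GLSM view on homological projective duality}, arXiv:2012.14109.

\bibitem[Ef]{Ef} A. Efimov, \emph{Maximal lengths of exceptional collections of line bundles}, J. Lond. Math. Soc. 90 (2014).

\bibitem[ES]{ES} G. Ellingsrud, S. A. Str\o mme, \emph{On the Chow ring of a geometric quotient}, Ann. of Math. 130 (1989).

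\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem[HLK]{HLK} D. Halpern-Leistner, K. Kemboi, \emph{Full exceptional collections of vector bundles on rank-two linear GIT quotients}, arXiv:2202.12876.

\bibitem[HLS]{HLS} D. Halpern-Leistner, S. Sam, \emph{Combinatorial constructions of derived equivalences}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Hi]{Hi} Y. Hirano, \emph{Derived Kn\"orrer periodicity and Orlov's theorem for gauged Landau--Ginzburg models}, Compos. Math. 153 (2017).

\bibitem[Is]{Isik} M. U. Isik, \emph{Equivalence of the derived category of a variety with a singularity category}, Int. Math. Res. Not. (2013).

\bibitem[Ka]{Ka} M. Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. 92 (1988).

\bibitem[Ki]{Ki} F. Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

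\bibitem[Ku]{Kuz} A. Kuznetsov, \emph{Homological projective duality}, Publ. Math. IH\'ES 105 (2007).

\bibitem[Or]{Or} D. Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, in Algebra, Arithmetic, and Geometry II, Progr. Math. 270, 2009.

\bibitem[Pe]{Per} A. Perry, \emph{Noncommutative homological projective duality}, Adv. Math. 350 (2019).

\bibitem[Re1]{Ren1} J. V. Rennemo, \emph{The fundamental theorem of homological projective duality via variation of GIT stability}, arXiv:1705.01437.

\bibitem[Re2]{Ren2} J. V. Rennemo, \emph{The homological projective dual of $\Sym^2\PP(V)$}, arXiv:1509.04107.

\bibitem[RS]{RS} J. V. Rennemo, E. Segal, \emph{Hori-mological projective duality}, arXiv:1609.04045.

\bibitem[Se]{Seg} E. Segal, \emph{Equivalences between GIT quotients of Landau--Ginzburg B-models}, Comm. Math. Phys. 304 (2011).

\bibitem[Sh]{Sh} I. Shipman, \emph{A geometric approach to Orlov's theorem}, Compos. Math. 148 (2012).

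\bibitem[\v SVdB]{SVdB} \v S. \v Spenko, M. Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. 210 (2017).

\bibitem[To]{To} Y. Toda, \emph{Categorical Donaldson--Thomas theory for local surfaces}, Lecture Notes in Math. 2350, Springer, 2024.

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{Cohen--Macaulayness of modules of covariants}, Invent. Math. 106 (1991).

\end{thebibliography}

\end{document}
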